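\documentclass[a4paper,cleveref,autoref]{lipics-v2021}
\usepackage{amsmath,amssymb}

\title{Exact Fault-Tolerant Distance Labels of Size Almost Linear in the Treewidth}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Shortest paths}
\keywords{Distance labeling, fault tolerance, treewidth, minor-free graphs}
\nolinenumbers
\hideLIPIcs

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fan}{\mathrm{fan}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Sep}{\mathrm{sep}}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a directed graph with $n$ vertices, non-negative edge lengths, and
treewidth~$w$. We show that, for any fixed $k\geq 1$ and $\eps>0$, the vertices of $G$
can be given labels of $O(w\,n^{\eps})$ words with the following property: for any
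vertices $s,t$ and any set $F$ of at most $k$ failed vertices, the labels of $s$, $t$
and $F$ determine the exact distance from $s$ to $t$ in $G-F$. The bound is optimal up
to the factor~$n^{\eps}$, whereas the previous bound was quadratic in~$w$. In
particular, all minor-free graphs have such labels of $O(n^{1/2+\eps})$ words. The
labels can be decoded in $O(w\,n^{\eps})$ time.
\end{abstract}

%=====================================================================
\section{Introduction}

\subparagraph{Background and problem statement.}
A \emph{distance labeling} of a graph $G$ assigns a short label to every vertex, so
that the distance between two vertices can be computed from their labels without
access to~$G$. For graphs with small separators the required label size is well
understood. Gavoille, Peleg, P\'erennes, and Raz~\cite{GPPR} let each vertex store its
distances to the separators above it in a recursive decomposition. This takes
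$O(w\log n)$ words in a graph with $n$ vertices and treewidth~$w$, and $O(\sqrt{n})$
words in a planar graph. They also proved that the latter bound is tight for weighted
planar graphs, up to logarithmic factors.\footnote{As in~\cite{BCGMW}, a word can hold
$O(\log n)$ bits or the length of a path. The treewidth and the minors of a directed
graph are those of its underlying undirected graph.}

Much less is known when vertices can fail. In a \emph{$k$-fault distance labeling} we
are given the labels of two vertices $s,t$ and of a set $F$ of at most $k$ vertices,
and we must report the distance from $s$ to $t$ in~$G-F$. Courcelle and
Twigg~\cite{CT} constructed labels of size $O(w^2\log^2 n)$ for graphs of treewidth or
clique-width~$w$. Their labels tolerate any number of failures, but they contain a
full distance matrix for each separator. For $w=\Theta(\sqrt{n})$, which is what one
gets in planar and minor-free graphs, this is no better than storing the whole graph.

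Bar-Natan, Charalampopoulos, Gawrychowski, Mozes, and Weimann~\cite{BCGMW} obtained
labels of $O(n^{2/3})$ words for a \emph{single} failure, in every hereditary class
with separators of size~$O(\sqrt{n})$. They asked two questions. Do non-trivial labels
exist for more than one failure? And is the gap between the exponent $2/3$ and the
fault-free exponent $1/2$ necessary? Both are instances of a more general question:
for a bounded number of failures, can the label size depend linearly on the separator
size, as it does when nothing fails?

\subparagraph{Our contribution.}
We answer the general question affirmatively, up to a factor~$n^{\eps}$. For any fixed
$k$ and $\eps>0$, every weighted directed graph of treewidth $w$ has a $k$-fault
distance labeling with labels of $O(w\,n^{\eps})$ words. The only property of the
graph that we use is the existence of balanced separators. We therefore obtain labels
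of size
\begin{itemize}
\item $O(n^{1/2+\eps})$ for graphs that exclude a fixed minor, since these have
      treewidth $O(\sqrt{n})$~\cite{AST};
\item $O(n^{\gamma+\eps})$ for any hereditary class with balanced separators of size
      $O(n^{\gamma})$, where $0<\gamma\leq 1$;
\item $O(c\,n^{\eps})$ for unweighted graphs of clique-width~$c$, by a simple
      reduction.
\end{itemize}
The first bound answers both questions of Bar-Natan et al.: the correct exponent
is~$1/2$, for one failure as well as for any fixed number of failures.

The linear dependence on $w$ cannot be improved. Take a complete directed graph on
$w+1$ vertices with integer lengths in $[L,2L)$. Every edge is a shortest path, so the
$w+1$ labels together determine $w(w+1)$ arbitrary numbers, and some label has
$\Omega(w\log L)$ bits.

\subparagraph{Related work.}
Smaller labels are possible if distances may be approximated. There are
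$(1+\eps)$-approximate labels of polylogarithmic size for undirected planar graphs
under any number of failures~\cite{ACG}, and for directed planar graphs under one
failure~\cite{BCGMW25}. For general undirected graphs, labels with a constant
approximation ratio were recently found for edge failures~\cite{HLRS} and for vertex
failures~\cite{Long}.

Exact distances under failures have mostly been studied for centralized data
structures. Oracles of near-quadratic size are known for one failure~\cite{BK,DTCR}
and for two failures~\cite{DP} in directed graphs. For any fixed number of failures
there are oracles for undirected graphs~\cite{DG,DR} (with edge failures) and for
planar graphs~\cite{CMT}. An oracle may consult data that belongs to none of the query
vertices, so these results do not directly give short labels.

We borrow two ideas from this line of work. One is to divide the replacement paths
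between the pairs of endpoints and the failed vertices~\cite{BK,DTCR}. The other is to
exploit that the failures responsible for a long replacement path must hit every
shorter one, which is the starting point of Duan and Ren~\cite{DR}. We also use the
separator hierarchy of~\cite{GPPR}, a weight argument in the style of heavy-path
decompositions~\cite{ST}, and interval labels for ancestor queries~\cite{KNR}.

\subparagraph{Overview of our technique.}
Consider one piece of the separator hierarchy, and call the $O(w\log n)$ separator
vertices relevant to it \emph{terminals}. The terminals cut a shortest path in $G-F$
into segments. A segment that is changed by a failure can be treated recursively. The
real obstacle is formed by the ordinary segments, which may be far from all failures.
There are about $w^2$ of them, the failures decide which ones are used, and no label
has room for all of them.

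We prove the following dichotomy. For every pair of endpoints there are $O(1)$
\emph{default paths}. If a shortest path in $G-F$ is not a default path, then
\emph{each} of its ordinary segments can be read from the label of a failed vertex.
The default paths of one level become the ordinary segments of the next.

The reason for the dichotomy is that many replacement paths with the same endpoints
cannot be unrelated. By Ramsey's theorem, a long subsequence of them runs along a
common \emph{spine}. Each path in the subsequence has a failed vertex $f$ on the
spine, and it follows a stretch $\pi$ of the spine on one side of~$f$. We would like
$f$ to store all ways to continue from $\pi$ to a terminal, which we call the
\emph{fan} of~$\pi$. It can afford to do so if a fair share of these continuations
also pass through~$f$. If this is never the case, then the fans grow by a factor
$n^{\Theta(\eps)}$ again and again along the spine, which is possible only a constant
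number of times.

For this argument, each vertex must have only $O(1)$ continuations to each terminal.
We ensure this by selecting the continuations greedily in order of length, and by
applying the same spine argument to the greedy process.

%=====================================================================
\section{Fault-tolerant distance labels from balanced separators}

This section and the next are devoted to the following theorem.

\begin{theorem}\label{thm:main}
Fix an integer $k\geq 1$ and a real $\eps>0$. Let $G$ be a directed graph with $n$
vertices, non-negative edge lengths, and treewidth at most~$w$, where $w\geq1$. Then
$G$ has a $k$-fault distance labeling with labels of $O(w\,n^{\eps})$ words. A query
can be answered from the labels in $O(w\,n^{\eps})$ time.
\end{theorem}

Hidden constants depend only on $k$ and~$\eps$. We begin with the structure of
replacement paths, use it to handle a single piece of the hierarchy, and finally
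combine the pieces.

\subparagraph{Notation and terminology.}
We may assume that $G$ has no loops or parallel edges. Paths are directed and simple,
and a single vertex counts as a path. The \emph{interior} of a path is what remains
after removing its endpoints. We write $W[x,y]$ for the subpath of $W$ from $x$
to~$y$.

To break ties we number the edges $1,2,\ldots$, and we compare paths of equal length
by the sum of $2^i$ over their edges~$i$. The word \emph{shorter} always refers to
this order. Thus distinct paths with the same endpoints are never tied, and a proper
subpath of a path is shorter than the path.

A \emph{failure set} is a set of at most $k$ vertices. For a failure set~$F$, a path
is \emph{$F$-optimal} if it is the shortest path in $G-F$ between its endpoints.
Subpaths of $F$-optimal paths are $F$-optimal. A \emph{replacement path} is a path
that is $F$-optimal for some failure set~$F$. There are at most $n^2(n+1)^k$
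replacement paths. We set
\[
  \beta := \lceil (n+1)^{\eps/6}\rceil
  \qquad\text{and}\qquad
  q := \lceil 6(k+3)/\eps\rceil .
\]
Then $q$ is a constant, and $\beta^q > 2n^2(n+1)^k$. A number is \emph{round} if it
equals $c\beta^h$ for integers $0\leq c<\beta$ and $0\leq h<q$. There are at most
$q\beta$ round numbers.

Every set $A$ of vertices of $G$ has a subset $\Sep(A)$ of size at most $w+1$ such
that $A\setminus\Sep(A)$ splits into two sets, each of size at most $2|A|/3$, with no
edge between them~\cite[Chapter~7]{Cygan}. We apply this recursively, starting from
the set of all vertices. The non-empty sets that arise are the \emph{pieces}. They
form a tree of depth $O(\log n)$ in which each piece has at most two children.

The set $Z(A)$ of \emph{terminals} of a piece $A$ is the union of the separators of
$A$ and its ancestors. Note that $|Z(A)|=O(w\log n)$ and $Z(A)\cap A=\Sep(A)$. An
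\emph{$A$-path} is a replacement path whose interior lies in~$A$. A \emph{segment} is
an $A$-path with at least one edge whose endpoints are terminals and whose interior
contains no terminal. A family of paths is \emph{$r$-sparse} if it is closed under
taking subpaths and contains at most $r$ paths from $a$ to $b$, for all
vertices~$a,b$.

%---------------------------------------------------------------------
\subsection{Reduction to paths along a common spine}

We use Ramsey's theorem~\cite{Ramsey} in its standard form: for all $p,c,m$, if the
$p$-element subsets of a sufficiently large finite set are colored with $c$ colors,
then there are $m$ elements all of whose $p$-element subsets have the same color.

\begin{lemma}\label{lem:spine}
For every $m$ there is a number $R=R(k,m)$ with the following property. Suppose we are
given $R$ distinct paths from a vertex $a$ to a vertex $b$, each together with a
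failure set for which it is optimal. Then we can select paths $W_0,\ldots,W_m$ among
them, ordered from short to long and with failure sets $F_0,\ldots,F_m$, and vertices
$f_j\in F_j$ for $1\leq j\leq m$, such that
\begin{enumerate}[(i)]
\item $f_1,\ldots,f_m$ are distinct interior vertices of $W_0$, and they appear on
      $W_0$ in this order or in the reverse order;
\item for $1\leq j<m$, the subpath of $W_0$ between $f_{j+1}$ and $f_m$ is also a
      subpath of the interior of~$W_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $m\geq 2k+3$. Number the given paths from short to long, and list
the elements of each failure set in some order. We pass to a subsequence three times,
renumbering each time.

For $i<j$ the set $F_j$ contains a vertex of $W_i$, because $W_i$ is shorter than the
$F_j$-optimal path~$W_j$. This is an interior vertex, since $a,b\notin F_j$. Color
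$\{i,j\}$ by the position of such a vertex in the list of~$F_j$, and pass to a
monochromatic subsequence. Now every path $W_j$ except the first has a vertex
$f_j\in F_j$ that is interior to all earlier paths. These vertices are distinct,
because for $j<l$ the path $W_j$ contains $f_l$ but not~$f_j$.

Next, color a triple $i<j<l$ by whether $W_i$ visits $f_j$ before~$f_l$, and pass to a
monochromatic subsequence. Finally, color a quadruple $i<i'<j<l$ by whether $W_i$ and
$W_{i'}$ have the same subpath between $f_j$ and~$f_l$, and pass to a monochromatic
subsequence once more. If $R$ is large enough, we are left with $m+1$ paths
$W_0,\ldots,W_m$. They satisfy~(i).

The paths $W_0$ and $W_1$ visit $f_2,\ldots,f_m$ in the same order. Consider the
$m-2\geq 2k+1$ gaps between consecutive ones among these vertices. If the two paths
differ in a gap, then the failure set belonging to the longer of the two subpaths
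contains an interior vertex of the shorter one. Each vertex of $F_0$ is interior to at
most one gap of $W_1$, and each vertex of $F_1$ to at most one gap of~$W_0$. Hence the
paths differ in at most $2k$ gaps, and they agree in at least one. So the common color
of the quadruples is ``same subpath''. The quadruple $(0,j,j+1,m)$ now gives (ii) for
$j\leq m-2$. For $j=m-1$, property~(ii) only says that $f_m$ is interior
to~$W_{m-1}$.
\end{proof}

We call $W_0$ the \emph{spine}. The next observation lets us find vertices that are
spread evenly along it.

\begin{observation}\label{obs:spread}
Every set of at least $(2u)^q$ integers in $[0,\beta^q)$ contains elements
$x_1<\cdots<x_u$ such that, for some integer $0\leq h<q$, we have
$x_u-x_1<\beta^{h+1}$ and $x_{i+1}-x_i>\beta^h$ for all~$i$.
\end{observation}
\begin{proof}
Write the integers with $q$ digits in base $\beta$ and store them in a trie. Some node
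has at least $2u$ children, since otherwise there would be fewer than $(2u)^q$ leaves.
These children represent disjoint intervals of $\beta^h$ integers inside an interval
of $\beta^{h+1}$ integers. Take one element from every second child.
\end{proof}

\subparagraph{Arms and fans.}
Fix a piece~$A$. An \emph{out-arm} is an $A$-path whose first vertex is a terminal,
and an \emph{in-arm} is an $A$-path whose last vertex is a terminal. This terminal is
the \emph{root} of the arm, and the other endpoint is its \emph{tip}. An arm remembers
its type, so a path from a terminal to a terminal gives two arms. The total number of
arms is less than~$\beta^q$.

For a vertex $v$ on an arm $Q$, the \emph{cut} $Q|v$ is the part of $Q$ between its
root and~$v$, regarded as an arm of the same type. A family of arms is \emph{closed}
if it contains all cuts of its members. The \emph{weight} $\wt(Q)$ is the number of
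arms that have $Q$ as a cut, including $Q$ itself. Weights are defined with respect to
all arms of the piece, so they do not depend on any particular family. We have
$1\leq\wt(Q)<\beta^q$, and $\wt(Q|v)$ does not increase as $v$ moves away from the
root.

For a closed family $\cA$ and a path $\pi$, define
\[
  \fan_{\cA}(\pi) :=
  \{\text{out-arms in $\cA$ with suffix $\pi$}\}\ \cup\
  \{\text{in-arms in $\cA$ with prefix $\pi$}\}.
\]
Let $\pi$ be a subpath of a path~$J$. Cut the out-arms in $\fan_{\cA}(J)$ at the last
vertex of $\pi$, and the in-arms at the first vertex of~$\pi$. This maps
$\fan_{\cA}(J)$ injectively into $\fan_{\cA}(\pi)$, since the removed part is
determined by $J$ and~$\pi$. We refer to this map as \emph{cutting down to~$\pi$}.

\subparagraph{Probes and anchors.}
A \emph{probe at a vertex $f\in A$} is a pair $(\sigma,\pi)$ such that
\begin{itemize}
\item $\sigma$ is a replacement path that has $f$ as an endpoint;
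\item $\pi$ is a subpath of $\sigma$ that contains the other endpoint of~$\sigma$;
\item the numbers of edges of $\sigma$ and of $\pi$ are both round.
\end{itemize}
An arm $Q\in\fan_{\cA}(\sigma)$ is \emph{heavy} for this probe if
$\wt(Q)\geq\wt(Q|f)/\beta$. The probe is \emph{stable for $\cA$} if
\begin{equation}\label{eq:stable}
  |\fan_{\cA}(\pi)| \ \leq\
  2\beta\cdot\bigl|\{Q\in\fan_{\cA}(\sigma) : Q \text{ is heavy}\}\bigr| .
\end{equation}
The arms on the left need not contain $f$, but those on the right do. Stability will
thus allow $f$ to pay for the entire fan of~$\pi$.

Let $W$ be an $F$-optimal $A$-path. An \emph{anchor of $(W,F)$ for $\cA$} is a subpath
$\pi$ of the interior of $W$ such that some probe $(\sigma,\pi)$ at some vertex
$f\in F\cap A$ is stable for~$\cA$. We say that $f$ \emph{owns} the anchor. The pair
$(W,F)$ is \emph{anchored for $\cA$} if it has two vertex-disjoint anchors for~$\cA$.

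The following lemma is the heart of the construction. It allows the family to grow
from one path to the next, which we will need for the greedy process.

\begin{lemma}\label{lem:anchored}
There is a constant $K$, depending only on $k$ and $q$, with the following property.
Let $W_1,\ldots,W_K$ be distinct $A$-paths from $a$ to $b$, ordered from short to
long, where $W_j$ is $F_j$-optimal. Let $\cA_1\subseteq\cdots\subseteq\cA_K$ be closed
families of arms. Then $(W_j,F_j)$ is anchored for $\cA_j$ for some~$j$.
\end{lemma}
\begin{proof}
Define $g(r):=2q\,(4r+10)^q$, let $m$ be the result of applying $g$ to the number $1$
a total of $q+1$ times, and let $K:=R(k,m)$. Suppose that no $(W_j,F_j)$ is anchored
for~$\cA_j$.

Apply Lemma~\ref{lem:spine}, renumber the families along with the paths, and denote
the spine by~$S$. Reversing all edges of $G$ only exchanges in-arms and out-arms, so
we may assume that $S$ visits $f_1,\ldots,f_m$ in this order. We call these vertices
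\emph{marked}. They are interior to $S$, so they lie in~$A$. For a subpath $J$ of $S$
that contains a marked vertex, define
\[
  \Phi(J):=|\fan_{\cA_i}(J)|, \qquad
  \text{where $f_i$ is the first marked vertex on $J$.}
\]

\begin{quote}
\emph{Claim.} Let $r\geq1$. If $J$ contains at least $g(r)$ marked vertices, then $J$
has a subpath $J'$ with at least $r$ marked vertices and $\Phi(J')>\beta\cdot\Phi(J)$.
\end{quote}

\begin{quote}
\emph{Proof.} Let $f_i$ be the first marked vertex on~$J$. Split $J$ into $2q$
vertex-disjoint subpaths, each with at least $(4r+10)^q$ marked vertices. Call an arm
$Q\in\fan_{\cA_i}(J)$ \emph{steep} on one of these subpaths if the values $\wt(Q|v)$
at its two endpoints differ by a factor greater than~$\beta$. The function
$v\mapsto\wt(Q|v)$ is monotone along $J$ and takes values in $[1,\beta^q)$. So each
arm is steep on fewer than $q$ of the subpaths. Hence there is a subpath $J^*$ on
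which at least $\Phi(J)/2$ of the arms are not steep.

Apply Observation~\ref{obs:spread} with $u=2r+5$ to the positions of the marked
vertices on~$J^*$, measured in numbers of edges. We obtain an exponent $h$ and marked
vertices $z_0,\ldots,z_{2r+4}$, in this order. Let $j$ be such that $z_0=f_j$, and
note that $j\geq i$. For $1\leq l\leq 2r+3$, choose a vertex $v_l$ on $S[z_l,z_{l+1}]$
such that the number of edges of $S[z_0,v_l]$ is a multiple of~$\beta^h$. All these
numbers are less than $\beta^{h+1}$, so
\[
  \bigl(S[z_0,v_{r+1}],\,S[v_1,v_{r+1}]\bigr)
  \quad\text{and}\quad
  \bigl(S[z_0,v_{2r+3}],\,S[v_{r+3},v_{2r+3}]\bigr)
\]
are probes at~$f_j$. Their second components are vertex-disjoint, and each contains at
least $r$ marked vertices. Both are subpaths of $S[f_{j+1},f_m]$, and hence of the
interior of~$W_j$. Since $(W_j,F_j)$ is not anchored for $\cA_j$, one of the two
probes is not stable for~$\cA_j$. Call it $(\sigma,\pi)$.

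Take the arms in $\fan_{\cA_i}(J)$ that are not steep on $J^*$, and cut them down
to~$\sigma$. As $\cA_i\subseteq\cA_j$, this gives at least $\Phi(J)/2$ distinct arms
in $\fan_{\cA_j}(\sigma)$. Each of them is heavy, because its tip and $f_j$ both lie
on~$J^*$. Since (\ref{eq:stable}) fails, we get
\[
  |\fan_{\cA_j}(\pi)| \ >\ 2\beta\cdot\Phi(J)/2 \ =\ \beta\cdot\Phi(J).
\]
The first marked vertex on $\pi$ has an index larger than $j$, and so
$\Phi(\pi)\geq|\fan_{\cA_j}(\pi)|$. Thus we can take $J':=\pi$. \hfill$\lhd$
\end{quote}

By the choice of $m$ we can apply the claim $q+1$ times, starting from~$S$. After the
first application we have $\Phi\geq 1$, and after the last one we have
$\Phi\geq\beta^q$. This is a contradiction, as there are fewer than $\beta^q$ arms.
\end{proof}

%---------------------------------------------------------------------
\subsection{The construction for a single piece and its analysis}\label{sec:piece}

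We keep the piece $A$ fixed, and we let $K$ be the constant from
Lemma~\ref{lem:anchored}. Suppose we are given a $(2K+1)$-sparse family $\cE$ of
$A$-paths. Later, $\cE$ will come from the children of~$A$. We construct a family
$\cD$ of default paths and, for each $f\in A$, a set $\cS(f)$ of arms to be stored
by~$f$.

\subparagraph{Definition of the default paths and the stored arms.}
We first grow a closed family of arms.
\begin{itemize}
\item Initially, the family consists of all arms whose underlying path is in~$\cE$.
      It is closed because $\cE$ is closed under taking subpaths.
\item Then we go through the remaining arms from short to long, breaking ties
      arbitrarily. We add an arm $Q$ if two conditions hold. First, all its other cuts
      are in the current family. Second, there is a failure set $F$ such that $Q$ is
      $F$-optimal and $(Q,F)$ is \emph{not} anchored for the current family.
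\end{itemize}
We call the families that occur during this process \emph{stages}, and we denote the
final stage by~$\cA^*$. The stages are closed and form an increasing sequence. We now
define $\cD$ and~$\cS(f)$.
\begin{itemize}
\item An $A$-path $W$ belongs to $\cD$ if there is a failure set $F$ such that $W$ is
      $F$-optimal and $(W,F)$ is not anchored for~$\cA^*$.
\item For every stage $\cA$, every probe $(\sigma,\pi)$ at $f$ that is stable
      for~$\cA$, and every arm $Q\in\fan_{\cA}(\pi)$, consider two cuts of~$Q$. One
      is at the first vertex of~$\pi$. The other is at the terminal that comes next
      after the root when we walk from the root to the tip, if there is one. We put
      each of these cuts into $\cS(f)$, provided its underlying path is in~$\cE$.
\end{itemize}

\subparagraph{Analysis of the size.}
We start with the default paths and the final stage.

\begin{lemma}\label{lem:sparse}
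The family $\cD$ is $K$-sparse. Moreover, every vertex is the tip of at most
$(6K+2)\,|Z(A)|$ arms in~$\cA^*$.
\end{lemma}
\begin{proof}
If $W'$ is a subpath of $W$, then every anchor of $(W',F)$ is an anchor of $(W,F)$.
Hence $\cD$ is closed under taking subpaths. By Lemma~\ref{lem:anchored} with
$\cA_1=\cdots=\cA_K=\cA^*$, it has fewer than $K$ paths with any given endpoints.

Now fix a type, a root, and a tip. At most $2K+1$ arms with these data are in the
initial family. The others were added from short to long, and each had a failure set
with which it was not anchored for the stage at that moment. By
Lemma~\ref{lem:anchored} there are fewer than $K$ of them. Summing over the two types
and all roots gives the bound.
\end{proof}

\begin{lemma}\label{lem:size}
For every $f\in A$ we have $|\cS(f)|=O(\beta^5\,|Z(A)|)$.
\end{lemma}
\begin{proof}
Consider a probe $(\sigma,\pi)$ at $f$ that is stable for some stage, and let $\cA$ be
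the last such stage. Fans only grow, so the probe contributes at most
$2\,|\fan_{\cA}(\pi)|$ arms to $\cS(f)$ over all stages together. By~(\ref{eq:stable})
this is at most $4\beta$ times the number of heavy arms in $\fan_{\cA^*}(\sigma)$.
Hence $|\cS(f)|\leq 4\beta T$, where $T$ is the number of triples $(\sigma,\pi,Q)$
such that $(\sigma,\pi)$ is a probe at $f$ and $Q$ is a heavy arm in
$\fan_{\cA^*}(\sigma)$. We count the triples in three steps.
\begin{itemize}
\item The cut $Q|f$ is an arm in $\cA^*$ with tip~$f$. By Lemma~\ref{lem:sparse} there
      are $O(|Z(A)|)$ choices for it.
\item Both $f$ and the tip of $Q$ are endpoints of~$\sigma$. So $Q$ either equals
      $Q|f$, or extends it by exactly~$\sigma$. In both cases the number of additional
      edges is round, which gives $q\beta$ choices. Two distinct extensions of $Q|f$
      by the same number of edges are never cuts of the same arm. Their weights
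      therefore sum to at most $\wt(Q|f)$, and at most $\beta$ of them are heavy. Thus
      there are at most $q\beta^2$ choices for $Q$, given~$Q|f$.
\item Given $Q$, the paths $\sigma$ and $\pi$ are determined by their numbers of
      edges. This leaves at most $(q\beta)^2$ choices.
\end{itemize}
We conclude that $T=O(\beta^4\,|Z(A)|)$.
\end{proof}

\subparagraph{Proof of the dichotomy.}
We now show that the failed vertices know all the $\cE$-segments of a path that is not
a default path.

\begin{lemma}\label{lem:dichotomy}
Let $W\notin\cD$ be an $F$-optimal $A$-path, and let $e\in\cE$ be a segment that is a
subpath of~$W$. Then there is a vertex $f\in F\cap A$ such that $e$ is the
concatenation of at most two arms from~$\cS(f)$.
\end{lemma}
\begin{proof}
Let $e=W[y,y']$, and write $u<v$ if $u$ comes before $v$ on~$W$. We first identify two
situations in which an anchor gives us what we want.

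\begin{quote}
\emph{Claim.} Let $\pi=W[x,x']$ be an anchor of $(W,F)$ for some stage~$\cA$. The
conclusion of the lemma holds if
(a)~$\pi$ is a subpath of~$e$, or
(b)~$x\leq y$ and $x'\leq y'$, and the in-arm $W[x,y']$ belongs to~$\cA$.
\end{quote}

\begin{quote}
\emph{Proof.} Let $f$ own~$\pi$. In situation~(a), the out-arm $W[y,x']$ and the
in-arm $W[x,y']$ are subpaths of~$e$. Hence they are in the initial family, and so in
$\fan_{\cA}(\pi)$. Their cuts at $x$ are $W[y,x]$ and $W[x,y']$. These paths are in
$\cE$, so both cuts were put into~$\cS(f)$.

In situation~(b), the in-arm $W[x,y']$ is in $\fan_{\cA}(\pi)$. Since $e$ is a
segment, the next terminal after its root $y'$ is~$y$. So $e$ was put into~$\cS(f)$.
\hfill$\lhd$
\end{quote}

Since $W\notin\cD$, the pair $(W,F)$ has two vertex-disjoint anchors for~$\cA^*$. At
most one of them contains~$e$. Let $\pi=W[x,x']$ be one that does not. If $\pi$ is a
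subpath of $e$, we are done by~(a). Otherwise neither of $\pi$ and $e$ contains the
other, and we have the following cases.
\begin{itemize}
\item \emph{Case I: $x<y$ and $x'<y'$, and the in-arm $W[x,y']$ is in~$\cA^*$.}

      Then (b) applies.

\item \emph{Case II: $x<y$ and $x'<y'$, and the in-arm $W[x,y']$ is not in~$\cA^*$.}

      Let $Q$ be the shortest cut of this in-arm that is not in~$\cA^*$, and let $\cA$
      be the stage at the moment when $Q$ was considered. The other cuts of $Q$ are in
      $\cA^*$ and are shorter than $Q$, so they were already in~$\cA$. Since $Q$ is
      $F$-optimal and was not added, $(Q,F)$ is anchored for~$\cA$.

      Let $W[x_1,x_1']$ be one of its anchors. It is also an anchor of $(W,F)$
      for~$\cA$. It lies in the interior of $Q$, so $x_1'<y'$ and $W[x_1,y']$ is a cut
      of $Q$ other than~$Q$. In particular, $W[x_1,y']\in\cA$. If $x_1>y$ then
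      (a) applies, and otherwise (b) applies.

\item \emph{Case III: $x>y$ and $x'>y'$.}

      This is the mirror image of Cases~I and~II. We use the out-arm $W[y,x']$, and
      the version of~(b) for out-arms, which has the same proof. \qedhere
\end{itemize}
\end{proof}

%---------------------------------------------------------------------
\subsection{Extension to the whole hierarchy}

We process the pieces bottom-up. For a piece $A$, let $\cE_A$ consist of all
replacement paths without interior vertices, together with the default paths of the
children of~$A$. These are all $A$-paths. There are at most two children, so by
Lemma~\ref{lem:sparse} and induction $\cE_A$ is $(2K+1)$-sparse. We can therefore
apply the construction of Section~\ref{sec:piece} to $\cE_A$. Denote its results by
$\cD_A$ and $\cS_A(f)$. Note that $\cD_A$ is again $K$-sparse, so nothing accumulates
over the levels.

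We call an arm of $A$ \emph{listed} if its underlying path is in $\cE_A\cup\cD_A$. The
listed arms form a closed family, which contains all the sets $\cS_A(f)$.

\subparagraph{Label definition.}
For every piece $A$ that contains $v$, the label of a vertex $v$ stores
\begin{enumerate}
\item all listed arms of $A$ whose tip is $v$, and
\item all arms in $\cS_A(v)$.
\end{enumerate}
There are $O(|Z(A)|)$ arms of the first kind and $O(\beta^5|Z(A)|)$ of the second, and
$v$ lies in $O(\log n)$ pieces. So a label stores $O(w\beta^5\log^2 n)$ arms. In
Section~\ref{sec:decode} we will represent each of them by $O(1)$ words.

Fix a query $(s,t,F)$. We say that a path is \emph{available} if it is a concatenation
of arms that are stored in the labels of $F\cup\{s,t\}$.

\begin{lemma}\label{lem:induction}
Let $W$ be an $F$-optimal $A$-path. Suppose that one endpoint of $W$ is in $Z(A)$, and
that the other is in $Z(A)$ or in $\{s,t\}\cap A$. Then $W$ is available or
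$W\in\cD_A$.
\end{lemma}
\begin{proof}
We use induction on the size of~$A$. Suppose that $W\notin\cD_A$, and split $W$ at all
its terminals. Each resulting subpath $e$ has at least one endpoint in $Z(A)$. It
suffices to show that each such $e$ is available.

First suppose that $e\in\cE_A$. If both endpoints of $e$ are terminals, then $e$ is a
segment, and it is available by Lemma~\ref{lem:dichotomy}. Otherwise $e$ is a listed
arm whose tip is in $\{s,t\}\cap A$, and the label of the tip stores it.

Now suppose that $e\notin\cE_A$. Then $e$ has interior vertices. The vertices of $e$
that are not in $Z(A)$ are consecutive on $e$ and lie in $A\setminus\Sep(A)$, so they
all lie in the same child $B$ of~$A$. Since $Z(A)\subseteq Z(B)$, the induction
hypothesis applies to $e$ and~$B$. We have $e\notin\cD_B$ because
$\cD_B\subseteq\cE_A$. Hence $e$ is available.
\end{proof}

\begin{lemma}\label{lem:available}
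If $t$ is reachable from $s$ in $G-F$, then the $F$-optimal path $W$ from $s$ to $t$
is available.
\end{lemma}
\begin{proof}
Let $A$ be the deepest piece that contains all vertices of~$W$. Then $W$ contains a
vertex $y\in\Sep(A)$. By Lemma~\ref{lem:induction}, the path $W[s,y]$ is available or
belongs to~$\cD_A$. In the latter case it is a listed arm with tip $s$, so it is
available as well. The same argument applies to $W[y,t]$.
\end{proof}

%=====================================================================
\section{An efficient algorithm to decode the labels}\label{sec:decode}

By Lemma~\ref{lem:available}, the labels contain enough arms to assemble the shortest
path. They may also contain arms that pass through a failed vertex. The decoder has to
recognize these, although it cannot see their vertices.

\subparagraph{Representing an arm.}
For each piece and each of the two types, sort the listed arms lexicographically by
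their vertex sequences, read from the root to the tip. The \emph{rank} of an arm is
its position in this order. The ranks of the listed arms that have $Q$ as a cut form
an interval~$I(Q)$.

We represent a stored arm $Q$ by its piece, type, root, tip, length, rank, and the
interval~$I(Q)$. This takes $O(1)$ words. The label of $v$ also contains the name
of~$v$, and it keeps the arms with tip $v$ sorted by piece, type, and root. Since
$\beta^5=O(n^{5\eps/6})$, the label has $O(w\beta^5\log^2n)=O(w\,n^{\eps})$ words.

\begin{observation}\label{obs:test}
A vertex $f$ lies on a listed arm $Q$ if and only if $f$ is an endpoint of $Q$, or the
label of $f$ stores an arm $Q'$ with tip $f$ that has the same piece, type, and root
as $Q$, and for which $I(Q')$ contains the rank of~$Q$.
\end{observation}
\begin{proof}
Such an arm $Q'$ is a cut of $Q$, so its tip lies on~$Q$. Conversely, let $f$ be an
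interior vertex of~$Q$. Then $f$ belongs to the piece of $Q$, and the cut $Q|f$ is
listed. So the label of $f$ stores $Q':=Q|f$.
\end{proof}

\subparagraph{Answering a query.}
If $s$ or $t$ is in $F$, we report~$\infty$. Otherwise we collect the arms stored in
the labels of $F\cup\{s,t\}$, and we use Observation~\ref{obs:test} to discard those
that meet~$F$. Only $O(1)$ listed arms have a given piece, type, root, and tip, so
each test takes $O(\log n)$ time by binary search. We replace every remaining arm by a
single edge of the same length from its first vertex to its last vertex. Finally, we
run Dijkstra's algorithm from $s$ in the resulting graph, and report the distance
to~$t$.

Every edge of this graph stands for a path in $G-F$, so the reported value is never
too small. By Lemma~\ref{lem:available}, the $F$-optimal path from $s$ to $t$, if it
exists, is a concatenation of collected arms. None of these is discarded, so the
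reported value is exact. The running time is $O(w\beta^5\log^3 n)=O(w\,n^{\eps})$.
Theorem~\ref{thm:main} follows.

%=====================================================================
\section{Concluding remarks}

We have shown that, in terms of the treewidth, tolerating a fixed number of failures
increases the size of exact distance labels by a factor of at most~$O(n^{\eps})$.
Keeping all labels in one table also gives a $k$-fault distance oracle of size
$O(w\,n^{1+\eps})$ with query time $O(w\,n^{\eps})$. Two further consequences are
proved in the appendix.

\begin{corollary}\label{cor:more}
Fix $k\geq 1$ and $\eps>0$.
\begin{enumerate}[(i)]
\item Theorem~\ref{thm:main} remains true if edges are labeled as well, and $F$ is a
      set of at most $k$ vertices and edges.
\item Every unweighted graph, directed or undirected, with $n$ vertices and
      clique-width $c$ has a $k$-fault distance labeling with labels of
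      $O(c\,n^{\eps})$ words.
\end{enumerate}
\end{corollary}

Our result has three limitations. First, it loses a factor $n^{\eps}$ and not a
polylogarithmic one. It improves on the labels of Courcelle and Twigg when $w$ is at
least a fixed power of~$n$, but theirs remain smaller when $w$ is polylogarithmic. Do
$w\log^{O(1)}n$ words always suffice? Second, the constant $K$ comes from Ramsey's
theorem, so the dependence on $k$ and $1/\eps$ is enormous. It would be interesting to
make the dependence on $k$ polynomial. Third, the construction examines all failure
sets, and it takes $n^{O(k)}$ time once the separator hierarchy is given. We do not
know how to make the exponent of the construction time independent of~$k$.

%=====================================================================
%=====================================================================
\appendix
\section{Appendix}
\subsection{Proof of Corollary~\ref{cor:more}}

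\begin{proof}
In both parts we apply Theorem~\ref{thm:main}, with $\eps/2$ in place of $\eps$, to an
auxiliary graph with $O(n^2)$ vertices.
\begin{enumerate}[(i)]
\item Subdivide every edge once, giving one half the original length and the other
half length zero. The treewidth becomes at most $\max(w,2)$. An edge receives the label
of its subdividing vertex, and it fails when that vertex fails.

\item We treat an undirected edge as two opposite directed edges. A graph of
clique-width $c\leq n$ is built from single vertices, each with one of $c$ colors, by
three operations: disjoint union, recoloring a color class, and inserting all edges
from one color class to another. Merge each maximal chain of the two unary operations
into a single node. Such a node inserts edges for some ordered pairs of distinct colors
and then applies a map to the colors. The resulting expression tree has $O(n)$ nodes.

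The auxiliary graph contains the original vertices and, for every node $\tau$ and
color $i$, two new vertices $\mathrm{up}(\tau,i)$ and $\mathrm{down}(\tau,i)$. It has
the following edges.
\begin{itemize}
\item If a leaf $\tau$ creates the vertex $v$ with color $i$, we add the edges
      $v\to\mathrm{up}(\tau,i)$ and $\mathrm{down}(\tau,i)\to v$, of length zero.
\item If color $i$ at a node $\tau$ becomes color $i'$ at its parent $\tau'$, where
      possibly $i'=i$, we add the edges $\mathrm{up}(\tau,i)\to\mathrm{up}(\tau',i')$
      and $\mathrm{down}(\tau',i')\to\mathrm{down}(\tau,i)$, of length zero.
\item If the parent of $\tau$ inserts the edges from color $i$ to color $j$, we add
      the edge $\mathrm{up}(\tau,i)\to\mathrm{down}(\tau,j)$, of length one.
\end{itemize}
Consider a path between distinct original vertices $u$ and $v$ whose interior consists
of new vertices. It climbs the tree, uses exactly one edge of the third kind, and
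descends again. Such a path has length one, and it exists if and only if $uv$ is an
edge of the original graph. Hence distances between original vertices are preserved,
also after deleting any set of original vertices.

Finally, give each node $\tau$ a bag that contains the new vertices of $\tau$ and of
its children, and the original vertex if $\tau$ is a leaf. This is a tree decomposition
of the auxiliary graph of width less than~$6c$. \qedhere
\end{enumerate}
\end{proof}

\end{document}
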